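\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}[1]{\,{\rm e}^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\caC}{\mathcal C}
\newcommand{\caF}{\mathcal F}
\newcommand{\caL}{\mathcal L}
\newcommand{\caT}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Gibbs states of classical $O(N)$ spin systems from random wires}
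\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the translation-invariant Gibbs states of the classical nearest-neighbour $O(N)$ ferromagnet on $\bbZ^d$, for all $N\geq2$, all $d\geq3$, and all temperatures. They are the mixtures of the rotations of one extremal state, and this state is invariant under the rotations that fix its magnetisation. This extends Pfister's theorem from the XY model to the Heisenberg model and to all larger $N$. The proof compares different states through the correlations of random wires that start at distant sites.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The $O(N)$ spin system consists of unit vectors of $\bbR^N$, placed on the sites of $\bbZ^d$, that tend to align with their neighbours. Fr\"ohlich, Simon, and Spencer proved that it has long-range order at low temperatures when $d\geq3$ \cite{FSS}. The accepted picture is more precise: a pure phase should be specified by the direction of its magnetisation and by nothing else. The translation-invariant extremal Gibbs states would then form a sphere, and the symmetry $O(N)$ would break down to exactly $O(N-1)$.

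This picture is established when correlation inequalities are available. For the Ising model it is due to Lebowitz \cite{Leb} at the temperatures where the pressure is differentiable, and to Bodineau \cite{Bod} and Raoufi \cite{Rao} in general; see \cite{GPPS} for the $\phi^4$ model. For the XY model, $N=2$, it is a theorem of Pfister \cite{Pfi}, again where the pressure is differentiable; see also \cite{BFL,MMP,FP}. These works on the XY model depend on Ginibre's inequalities.

Much less is known for $N\geq3$. Giuliani and Ott have obtained the asymptotic expansion of correlations at low temperatures \cite{GO}, but an asymptotic expansion cannot decide whether two states are equal. Garban and de Montgolfier recently described the uniqueness question as out of reach without Griffiths' second inequality, even for translation-invariant states \cite[Remark 4]{GM}. For the quantum Heisenberg ferromagnet, the law of the total magnetisation on large tori has been identified at low temperatures \cite{OAI}; this concerns one observable in one state. We are not aware of a classification for any $N\geq3$ in the ordered regime.

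We prove here that the picture is correct for every $N\geq2$, every $d\geq3$, and every temperature. All periodic Gibbs states are covered.

The starting point is the article of Benassi and Ueltschi \cite{BU}. They represent the spin system by links that are paired at the sites, with a site weight that depends on the number of pairs. They detect long wires with the observable $\vp^{(1)}\vp^{(2)}$, and they deduce the correlations of wires at distant sites from Pfister's theorem. We go in the opposite direction. We insert wire ends $\vp^+=\vp^{(1)}+\ii\vp^{(2)}$ at distant sites, where we also alter the site weights. (The observable of \cite{BU} is $\frac12\Im(\vp^+)^2$.) The correlations of these wires obey an inequality that cannot hold if two Gibbs states have different statistics of local occupancies. We then show that these statistics determine the state up to a rotation.

Several other ideas are borrowed. The inequality comes from a theorem of Lee--Yang type. Such theorems are known for $N\leq3$, and for anisotropic interactions \cite{DN,LS}; see \cite{FR} for a survey. They do not cover our systems, so we prove the version that we need, with arguments in the spirit of \cite{Gar,HL,LS}. The passage from zeros to negative dependence is familiar from the theory of stable polynomials \cite{BBL}. Probing coexistence with quenched disorder recalls the work of Aizenman and Wehr \cite{AW}, and sparse random observations were used by Montanari \cite{Mon}. In the last step we view the signs of one spin component as an Ising model, as in \cite{CC}, and we use the random walk expansion of Brydges, Fr\"ohlich, and Spencer \cite{BFS} and an inequality of Lebowitz \cite{Leb}. Wires in an external field were studied by Lees and Taggi \cite{LT}.

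The restriction to $d\geq3$ comes from the infrared bound. We say nothing about Gibbs states that are not periodic.

Section \ref{sec not} collects the notation. Section \ref{sec setting} defines the spin system and its wires, and gives their elementary properties. The mechanism of the proof is described informally in Section \ref{sec heur}. The results, Theorems \ref{thm occ} and \ref{thm Gibbs}, are in Section \ref{sec results}. The inequalities for wire correlations are derived in Section \ref{sec zeros}, and the two theorems are proved in Sections \ref{sec markers} and \ref{sec final}.

\section{Notation}
\label{sec not}

The following symbols recur; each is defined in full where it first appears.

\begin{itemize}
\item $\vp_x=(\vp_x^{(1)},\dots,\vp_x^{(N)})$ is the spin at $x$, and $\vp_x^\pm=\vp_x^{(1)}\pm\ii\vp_x^{(2)}$. The product $u\cdot v=\sum_iu^{(i)}v^{(i)}$ is bilinear, also for complex vectors.
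\item $\nu,\nu'$ are Gibbs states, $\caT$ is the tail $\sigma$-algebra, $\tau_x$ is the translation by $x$, and $\gamma_\Lambda$ is the Gibbs expectation in $\Lambda$ given the spins outside.
\item $\bbT=(\bbZ/L\bbZ)^d$ is the torus, and $\nu^{\rm per}_L$ is its Gibbs measure.
\item $\sigma_k$ and $w_\kappa$ are site measures; $\sigma_0$ is the uniform probability measure on $\bbS^{N-1}$.
\item $n_x$ is the local occupancy of the wires, and $W_r$ is the function whose expectation is its generating function.
\item $Z[F]$ and $\langle F\rangle$ are the unnormalised and normalised expectations in an admissible system, and $\langle F;F'\rangle=\langle FF'\rangle-\langle F\rangle\langle F'\rangle$.
\item $m_x=\langle\vp_x^+\rangle$, $T_{xy}=\langle\vp_x^+\vp_y^+\rangle$, and $G_{xy}=\langle\vp_x^{(2)}\vp_y^{(2)}\rangle$.
\item $X$ is the set of markers, $\delta$ is their density, and $\eta_x=\pm1$ are their signs.
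\end{itemize}

\section{Setting}
\label{sec setting}

\subsection{Spins and Gibbs states}

We fix $d\geq3$, $N\geq2$, and $\beta>0$. For a finite $\Lambda\subset\bbZ^d$, let $\gamma_\Lambda$ denote the expectation with respect to the probability measure proportional to
\[
\exp\Bigl\{\beta\sum_{\{x,y\}\cap\Lambda\neq\emptyset}\vp_x\cdot\vp_y\Bigr\}\prod_{x\in\Lambda}\sigma_0(\dd\vp_x),
\]
the spins outside $\Lambda$ being fixed. Sums over $\{x,y\}$ always run over nearest-neighbour edges. A {\bf Gibbs state} is a probability measure $\nu$ on $(\bbS^{N-1})^{\bbZ^d}$ such that $\nu(\gamma_\Lambda f)=\nu(f)$ for all $\Lambda$ and all bounded $f$. It is {\bf periodic} if it is invariant under $(\ell\bbZ)^d$ for some $\ell$. We use the following general facts \cite[Chapters 7 and 14]{Geo}.

\begin{itemize}
\item[(G1)] If $\nu$ is a Gibbs state, so is $\nu(\cdot|A)$ for every $A\in\caT$ of positive probability, and so is $\nu(\cdot|\caT)$ almost surely. Further, $\gamma_\Lambda f\to\nu(f|\caT)$ in $L^1(\nu)$ as $\Lambda\uparrow\bbZ^d$. A Gibbs state is extremal if and only if it is trivial on $\caT$, and it is then clustering.
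\item[(G2)] A periodic Gibbs state has a $\caT$-measurable density with respect to the average of its translates.
\item[(G3)] A translation-invariant Gibbs state is a mixture of ergodic Gibbs states. Distinct ergodic states are mutually singular.
\end{itemize}

Let $r\in[0,1]^{\bbZ^d}$ with $r_x=1$ for all but finitely many $x$. Shortening each spin by the factor $r_x$ multiplies the Boltzmann weight by
\begin{equation}
\label{def W}
W_r(\vp)=\exp\Bigl\{\beta\sum_{\{x,y\}}(r_xr_y-1)\,\vp_x\cdot\vp_y\Bigr\}.
\end{equation}

\subsection{Site measures, wires, and sources}

Let $\dd\vp$ be the Lebesgue measure on the unit ball of $\bbR^N$, divided by the area of the sphere. For $k\geq1$ and $\kappa\geq0$ we set
\[
\sigma_k(\dd\vp)=\frac1{(k-1)!}\Bigl(\frac{1-|\vp|^2}2\Bigr)^{k-1}\dd\vp,\qquad w_\kappa(\dd\vp)=\e{\kappa(|\vp|^2-1)/2}\,\dd\vp.
\]
The divergence theorem gives, for smooth $f$ and all $k\geq0$,
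\begin{equation}
\label{div}
\sigma_k[\vp^{(i)}f]=\sigma_{k+1}[\partial_if],\qquad\sigma_0[\vp^{(i)}f]=w_\kappa[\partial_if+\kappa\vp^{(i)}f].
\end{equation}

Let $\eps=\frac12\e{-2d\beta-2}$ and $\kappa_*=2d\beta+1$. An {\bf admissible system} on the torus $\bbT$, with $L\geq4$, is given by fields $h_x\in[0,2]$ and site measures
\[
\mu_x=\sigma_0+\eps_xw_{\kappa_x},\qquad\eps_x\in\{0,\eps,-\eps\},\quad\kappa_x\geq\kappa_*,
\]
such that no two sites with $\eps_x<0$ are neighbours. At these sites $\mu_x$ is a signed measure. We define
\[
Z[F]=\int F(\vp)\exp\Bigl\{\beta\sum_{\{x,y\}}\vp_x\cdot\vp_y+\sum_xh_x\vp_x^{(1)}\Bigr\}\prod_{x\in\bbT}\mu_x(\dd\vp_x),
\]
and $Z=Z[1]$, $\langle F\rangle=Z[F]/Z$. The exponential depends on $\vp_x$ through the factor $\e{u_x\cdot\vp_x}$, where $u_x=\beta\sum_{y\sim x}\vp_y+h_xe_1$. We write
\[
u_x^+=u_x^{(1)}+\ii u_x^{(2)}=\beta\sum_{y\sim x}\vp_y^++h_x.
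\]

The wire representation of \cite[Section 6]{BU} applies to these systems. By rotation invariance, odd moments of $\mu_x$ vanish and
\begin{equation}
\label{pairings}
\mu_x\Bigl[\prod_{j=1}^{2n}v_j\cdot\vp\Bigr]=a_x(n)\sum_{\text{pairings}}\;\prod_{\{i,j\}}v_i\cdot v_j,\qquad a_x(n)=\frac{\Gamma(\frac N2)\,\mu_x[|\vp|^{2n}]}{2^n\,\Gamma(n+\frac N2)}.
\end{equation}
Let $F$ be a product of factors $\vp_x^+$, which we call {\bf sources}. Expanding the exponential produces $j_e$ links on each edge $e$ and $j_x$ field ends at each site $x$. By \eqref{pairings}, the link ends, field ends, and sources at a site are then paired in all possible ways. Let $n_x$ be the number of pairs at $x$. The result is a collection $\boldsymbol w$ of closed and open wires. A closed wire contributes a factor $N$. An open wire contributes the product of the vectors at its two ends, which are $e_1$ for a field end and $e_1+\ii e_2$ for a source. This product is 0 for two sources and 1 otherwise. Hence
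\begin{equation}
\label{wires}
Z[F]=\sum_{\boldsymbol w}N^{\#\text{closed wires}}\prod_e\frac{\beta^{j_e}}{j_e!}\prod_x\frac{h_x^{j_x}}{j_x!}\,a_x(n_x),
\end{equation}
where the sum is restricted to configurations in which no wire joins two sources. In particular, $\nu_L^{\rm per}(W_r)$ is the expectation of $\prod_xr_x^{2n_x}$ in the wire model.

\begin{proposition}
\label{prop basic}
Every admissible system has the following properties.
\begin{itemize}
\item[(a)] $Z>0$, and $|\langle F\rangle|\leq3^{|A|}\|F\|_\infty$ if $F$ depends only on the spins in $A$.
\item[(b)] If $F$ is a product of sources, $Z[F]$ is nonnegative and nondecreasing in the fields.
\item[(c)] Let $i\in\{1,2\}$. If $F$ is a monomial in the $i$th components, times a nonnegative function of the other components, then $Z[F]\geq0$.
\item[(d)] For $F$ as in {\rm(b)} or {\rm(c)}, changing one $\eps_x$ from $0$ to $\pm\eps$ multiplies $Z[F]$ by a number in $[\frac12,\frac32]$.
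\item[(e)] We have $m_x,T_{xy},G_{xy}\in[0,1]$. There is $c=c(d,N,\beta)>0$ such that, for all neighbours $x,y$ and all $z$,
\[
m_x\geq c\,m_y^2,\qquad T_{xz}\geq c\,T_{yz}^2.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Use polar coordinates $\vp_x=s\theta$ at the sites where $\eps_x<0$. Integration over $s$ multiplies the weight of the unit spin $\theta$ by
\[
1-\eps\int_0^1s^{N-1}\e{\kappa_x(s^2-1)/2}\e{(s-1)u_x\cdot\theta}\,\dd s\;\geq\;\tfrac12.
\]
These integrations are independent because the sites are not neighbours. If $\mu_x$ is replaced by $|\mu_x|$, the factor is at most $\frac32$. This gives (a).

The claim (b) follows from \eqref{wires}. So does the corresponding case of (d), since $|\mu_x[|\vp|^{2n}]-1|\leq\frac12$.

For (c), we expand only the part of the exponential that involves the $i$th components. The coefficients are nonnegative and odd powers integrate to zero. Let $\hat\vp\in\bbR^{N-1}$ denote the other components of a spin, and $\rho=(1-|\hat\vp|^2)^{1/2}$. The image of $(\vp^{(i)})^{2n}\sigma_0$ under $\vp\mapsto\hat\vp$ has density $c_N\rho^{2n-1}$. The image of $(\vp^{(i)})^{2n}w_\kappa$ has a density between 0 and $c_N\rho^{2n+1}$. This proves (c) and the rest of (d).

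By reflection symmetry, $m_x=\langle\vp_x^{(1)}\rangle$ and $T_{xy}=\langle\vp_x^{(1)}\vp_y^{(1)}\rangle-G_{xy}$. The first claim of (e) then follows from (b) and (c). For the second, (d) lets us assume that $\eps_x=0$. Let $F=1$ or $F=\vp_z^+$, and let $\vartheta(s)$ be the value of $Z[\vp_y^+F]$ when the spin at $x$ is uniform on the sphere of radius $s$. Since $(\partial_1+\ii\partial_2)\vp^+=0$, Eq.\ \eqref{div} and positivity give
\[
Z[\vp_x^+F]\geq\beta\int_0^1s^{N-1}\vartheta(s)\,\dd s.
\]
By \eqref{wires}, $\vartheta$ is a power series with nonnegative coefficients. Thus $\vartheta(s)\geq\vartheta(\frac12)$ for $s\geq\frac12$, and $\vartheta(1)^2\leq\vartheta(\frac12)\vartheta(2)$. Finally $\vartheta(2)\leq CZ$ by (a).
\end{proof}

\subsection{Sources that erase a site weight}

The next identity is the link between wires and phase coexistence. Suppose that $\eps_x=\eta\eps$ with $\eta=\pm1$, and let
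\begin{equation}
\label{def S}
S_x=(\kappa_x-\eta\eps)\,\vp_x^++u_x^+.
\end{equation}
This is $h_x$ plus a positive combination of the sources at $x$ and its neighbours.

\begin{proposition}
\label{prop erase}
If $F$ depends neither on $\vp_x$ nor on $\eta$, then $Z[S_xF]$ does not depend on $\eta$.
\end{proposition}

\begin{proof}
Fix the other spins. Let $f_1=\vp_x^+\e{u_x\cdot\vp_x}$ and $f_2=(\kappa_x\vp_x^++u_x^+)\e{u_x\cdot\vp_x}$. By \eqref{div} we have $\sigma_0[f_1]=w_{\kappa_x}[f_2]$. The integral over $\vp_x$ is therefore
\[
(\sigma_0+\eta\eps w_{\kappa_x})[f_2-\eta\eps f_1]=\sigma_0[f_2]-\eps^2w_{\kappa_x}[f_1].\qedhere
\]
\end{proof}

\section{Wire correlations and coexistence --- Heuristics}
\label{sec heur}

This section is not used in the proofs. Take $n$ distant sites and write $\sigma_0=\frac12\sum_{\eta=\pm1}(\sigma_0+\eta\eps w_\kappa)$ at each of them. The partition function becomes an average of partition functions $Z(\eta)$, which define a probability $\pi(\eta)\propto Z(\eta)$ on the signs. Each sign is a noisy measurement of a local occupancy. In a pure phase the signs are nearly independent, and they are $+1$ with a probability $p$ that depends on the phase. Let $\Psi(p)$ be minus the relative entropy of the Bernoulli($p$) product measure with respect to $\pi$, divided by $n$. Then $\Psi\leq0$, and $\Psi\approx0$ at the value of $p$ of any phase. If $\Psi$ is strictly concave, all phases have the same $p$.

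The second derivative of $\Psi$ has a negative part, due to the entropy, and a part that involves the mixed differences of $\log Z(\eta)$ in $\eta_x$ and $\eta_y$. By Proposition \ref{prop erase}, the latter are also the mixed differences of $\log R_{xy}$, where
\begin{equation}
\label{def R}
R_{xy}=\frac{\langle S_xS_y\rangle}{\langle S_x\rangle\langle S_y\rangle}=\frac{Z[S_xS_y]\,Z}{Z[S_x]\,Z[S_y]}.
\end{equation}
Wires that start at sources repel one another, in the sense that the matrix $(1-R_{xy})$ is positive semidefinite. Its off-diagonal entries are small and can be traded for its diagonal entries $1-R_{xx}$. The entropy contributes $-1$ on the same scale, so it wins by $R_{xx}$. This margin is positive in an ordered phase because two long wires can start at the same site.

\section{Main results --- Gibbs states and their symmetry}
\label{sec results}

Recall that $d\geq3$, $N\geq2$, and $\beta>0$ are arbitrary. Our first result says that the local occupancies of the wires have the same statistics in all phases.

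\begin{theorem}
\label{thm occ}
For every $r$ as in \eqref{def W} there is a number $\Phi(r)$ such that, for every translation-invariant Gibbs state $\nu$,
\[
\nu(W_r|\caT)=\Phi(r)\qquad\nu\text{-almost surely.}
\]
\end{theorem}

This theorem is proved in Section \ref{sec markers}. It leads to the classification.

\begin{theorem}
\label{thm Gibbs}
There exist $m_*\geq0$ and Gibbs states $\nu^a$, $a\in\bbS^{N-1}$, with the following properties.
\begin{itemize}
\item[(a)] Each $\nu^a$ is translation-invariant and extremal, and $\nu^a(\vp_x)=m_*a$. The image of $\nu^a$ under $O\in O(N)$ is $\nu^{Oa}$. If $m_*=0$, all the $\nu^a$ are equal.
\item[(b)] Every periodic Gibbs state is of the form $\int\nu^a\,\pi(\dd a)$, with $\pi$ a probability measure on $\bbS^{N-1}$.
\item[(c)] As $L\to\infty$, $\nu_L^{\rm per}$ converges to $\nu^{\rm per}=\int\nu^a\,\sigma_0(\dd a)$, and
\[
\lim_{\|x\|\to\infty}\nu^{\rm per}(\vp_0\cdot\vp_x)=m_*^2.
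\]
\end{itemize}
\end{theorem}

The proof is in Section \ref{sec final}.

By (c) and \cite{FSS}, $m_*>0$ when $\beta$ is large. The pure phases then form a sphere, and the symmetry group of each of them is $O(N-1)$. The theorem excludes, at every temperature, a periodic phase that selects a second direction in spin space, a nematic phase without magnetisation, and the coexistence of phases that are not rotations of one another.

Even for $N=2$ the statement goes beyond \cite{Pfi}, since no temperature is excluded. All translation-invariant Gibbs states have the same energy, so the differentiability assumed in \cite{Pfi} and in \cite[Theorem 5.2]{BU} always holds for $d\geq3$.

\section{Zeros of the partition function and wire correlations}
\label{sec zeros}

The aim of this section is the following proposition.

\begin{proposition}
\label{prop ineq}
Consider an admissible system where all $h_x>0$.
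\begin{itemize}
\item[(a)] The matrix $(m_xm_y-T_{xy})_{x,y\in\bbT}$ is positive semidefinite.
\item[(b)] For all $x,y$, we have $0\leq m_xm_y-T_{xy}\leq2G_{xy}$.
\end{itemize}
\end{proposition}

We deduce it from the absence of zeros when the fields are complex vectors in
\[
\Omega=\bigl\{z\in\bbC^N:\Re z^{(1)}>|\Im(z^{(2)},\dots,z^{(N)})|\bigr\}.
\]

\begin{lemma}
\label{lem heat}
Let $Y$ be a standard Gaussian vector in $\bbR^N$. If a polynomial $P$ has no zeros in $\Omega$, then neither has $z\mapsto\bbE\,P(z+Y)$.
\end{lemma}

\begin{proof}
We multiply the last $N-1$ variables by $\ii$ and write $z=(z_1,z_\perp)$. Let $\chi(z)=\Re z_1-|\Re z_\perp|$; this function is superadditive and Lipschitz. The domain becomes $\{\chi>0\}=\caC+\ii\bbR^N$, where $\caC$ is the open forward light cone. The Gaussian average becomes $\e{\Box/2}$ with $\Box=\partial_1^2-\sum_{i\geq2}\partial_i^2$. Call a polynomial {\it stable} if it has no zeros in $\{\chi>0\}$. By Hurwitz's theorem, it is enough to show that $\e{t\caL_b}$ preserves stability for $t,b>0$, where $\caL_b=\Box+b\,\partial_1^2$.

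{\it Step 1: Two observations.} Let $Q$ be stable and $u\in\caC$. If $\chi(z)>0$, the roots of $\zeta\mapsto Q(z+\zeta u)$ have negative real parts, so $\Re(\partial_uQ/Q)(z)\geq0$. By the open mapping theorem, $\partial_uQ$ is stable or identically zero. Applying the same inequality to $\partial_uQ$, we get
\begin{equation}
\label{GL}
\Re\frac{\partial_u^2Q(z)}{\partial_uQ(z)}\geq0\qquad\text{whenever }\chi(z)\geq0\text{ and }\partial_uQ(z)\neq0.
\end{equation}

Next, let $A_b={\rm diag}(1+b,-1,\dots,-1)$ and let $q\in\bbR^N$ satisfy $q_1=1\geq|q_\perp|$. Then $u=A_bq$ belongs to $\caC$ and $q\cdot u>0$. By the reverse Cauchy--Schwarz inequality for $A_b$, the matrix $uu^{\rm T}/(q\cdot u)-A_b$ is positive semidefinite. It annihilates $q$. Therefore every real symmetric matrix $B$ whose quadratic form is nonpositive on $q^\perp$ satisfies
\begin{equation}
\label{LA}
\Tr A_bB\geq\frac{u\cdot Bu}{q\cdot u}.
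\end{equation}

{\it Step 2: A first contact.} Let $P$ be stable and nonconstant, and let $\alpha(t)$ be the supremum of $\chi$ over the zeros of $P_t=\e{t\caL_b}P$. Suppose that a polynomial $Q$ of degree at most $D=\deg P$ has no zeros within distance $\varrho\leq1$ of $z$. Factorising on complex lines, we find $|Q|\leq2^D|Q(z)|$ on this ball. Cauchy's estimates give $|\caL_b^jQ(z)|\leq C\varrho^{-2j}|Q(z)|$, so that $\e{s\caL_b}Q(z)\neq0$ for $|s|\leq c\varrho^2$. It follows that $\alpha(t+s)\leq\alpha(t)+C\sqrt{|s|}$ for small $s$ of either sign. Thus $\alpha$ is finite and continuous, and $\alpha(0)\leq0$.

Assume that $\alpha(t_1)>0$ for some $t_1>0$. Choose $\lambda>0$ with $\alpha(t_1)>\lambda t_1$, and let $t_0$ maximise $\alpha(t)-\lambda t$ on $[0,t_1]$. Then $t_0>0$ and $\alpha(t_0-s)\leq\alpha(t_0)-\lambda s$ for $s\in[0,t_0]$. Take zeros $z_j$ of $P_{t_0}$ with $\chi(z_j)\to\alpha(t_0)$. After normalising their coefficients, the polynomials $P_{t_0}(z_j+\cdot)$ converge along a subsequence to a polynomial $Q\not\equiv0$ with $Q(0)=0$. By superadditivity of $\chi$ and Hurwitz's theorem,
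\begin{equation}
\label{contact}
\e{-s\caL_b}Q\text{ has no zeros in }\{\chi>-\lambda s\},\qquad0\leq s\leq t_0.
\end{equation}

Let $p$ be the homogeneous part of $Q$ of lowest degree $k\geq1$. It is stable, as a limit of rescalings of $Q$. We normalise $Q$ so that $p(e_1)=1$. For real $y$, homogeneity and stability show that $\zeta\mapsto p(\zeta e_1+y)$ has only real roots. In particular $p$ is real. Let $q=\nabla p(e_1)/k$. Then $q_1=1$, and $q\cdot u\geq0$ for $u\in\caC$ by Step 1. Hence $|q_\perp|\leq1$.

{\it Step 3: The case $k=1$.} Here $q=\nabla Q(0)$. Let $B=\Re\Hess Q(0)$. For real $y\perp q$ and small real $s$, the equation $Q(\zeta e_1+\ii sy)=0$ has a solution with $\Re\zeta=\frac12s^2\,y\cdot By+O(s^3)$. Stability forces $y\cdot By\leq0$. Eqs \eqref{GL} and \eqref{LA} then give $\Re\caL_bQ(0)\geq0$. Now $\zeta\mapsto\e{-s\caL_b}Q(\zeta e_1)$ vanishes at some $\zeta=s\,\caL_bQ(0)+O(s^2)$. For small $s>0$ this contradicts \eqref{contact}.

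{\it Step 4: The case $k\geq2$.} Let $B=\Hess p(e_1)$. For real $y\perp q$ we have $p(e_1+sy)=\prod_j(1-s\zeta_j)$ with real $\zeta_j$ of sum zero. Then $y\cdot By=-\sum_j\zeta_j^2\leq0$. Eqs \eqref{GL} and \eqref{LA}, with $b/2$ in place of $b$, give
\[
\caL_bp(e_1)=\caL_{b/2}\,p(e_1)+\tfrac b2k(k-1)>0.
\]
On the other hand, $\e{-\caL_b}p(z)=\lim_{s\downarrow0}s^{-k/2}(\e{-s\caL_b}Q)(\sqrt sz)$ is stable by \eqref{contact}. Its restriction
\[
\e{-\caL_b}p(\zeta e_1)=\zeta^k-\caL_bp(e_1)\,\zeta^{k-2}+\dots
\]
is even or odd, so all its roots are imaginary. But the sum of their squares is $2\caL_bp(e_1)>0$, a contradiction.

We conclude that $\alpha(t)\leq0$ for all $t\geq0$.
\end{proof}

\begin{lemma}
\label{lem LY}
In an admissible system, replace $\sum_xh_x\vp_x^{(1)}$ by $\sum_xz_x\cdot\vp_x$. The partition function does not vanish when all $z_x\in\Omega$.
\end{lemma}

\begin{proof}
We have $\sigma_0[\e{z\cdot\vp}]=f(z\cdot z)$ with $f(s)=\sum_n\frac{\Gamma(N/2)}{n!\,\Gamma(n+N/2)}(\frac s4)^n$. This entire function has order $\frac12$, and its zeros are negative because those of the Bessel function $J_{N/2-1}$ are real. By \eqref{div},
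\[
(\sigma_0+\eps_x\sigma_1)[\e{z\cdot\vp}]=f_x(z\cdot z),\qquad f_x=f+2\eps_xf'.
\]
The zeros of $f_x$ are real since $\Im f'/f\neq0$ off the real axis. They are negative since its Taylor coefficients are positive. Thus $f_x(s)=f_x(0)\prod_j(1+s/c_{x,j})$ with $c_{x,j}>0$.

We have $z\cdot z\notin(-\infty,0]$ for $z\in\Omega$. Indeed, in the coordinates of the previous proof, $z\cdot z$ is the Lorentz square of a vector $v+\ii v'$ with $v\in\caC$. If it is real, $v'$ is Lorentz-orthogonal to $v$, hence spacelike or zero, and the square is positive. So the partial products of $\prod_xf_x(z_x\cdot z_x)$ are polynomials without zeros in $\Omega^\bbT$.

Now $\mu_x=\e{\kappa_x(|\vp|^2-1)/2}(\sigma_0+\eps_x\sigma_1)$ and $2\vp_x\cdot\vp_y=|\vp_x+\vp_y|^2-|\vp_x|^2-|\vp_y|^2$. Up to a positive constant, the partition function is therefore
\[
\bbE\prod_xf_x(\tilde z_x\cdot\tilde z_x),\qquad\tilde z_x=z_x+\sqrt\beta\sum_{e\ni x}Y_e+\sqrt{\kappa_x-2d\beta}\;Y_x,
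\]
with independent standard Gaussian vectors $Y_e,Y_x$.

Each Gaussian average has the form $P\mapsto\bbE\,P((z_x+c_xY)_x)$ with all $c_x\geq0$. It preserves polynomials without zeros in $\Omega^\bbT$. To see this, fix $z\in\Omega^\bbT$, take $s>0$ small, and apply Lemma \ref{lem heat} to $v\mapsto P((z_x-sc_xe_1+c_xv)_x)$ at the point $v=se_1$.

The partial products are bounded by $\prod_xf_x(|\tilde z_x|^2)\leq C\e{\sum_x|\tilde z_x|}$, so their averages converge locally uniformly. The limit is positive at $z=0$, and Hurwitz's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop ineq}]
Let $Z(z^+,z^-)$ be the partition function with field term $\sum_x(z_x^+\vp_x^++z_x^-\vp_x^-)$. The given system corresponds to $z^\pm=h/2$. By Lemma \ref{lem LY} there are no zeros when all $\Re z_x^\pm>0$. Rotation invariance gives $Z(\lambda z^+,z^-/\lambda)=Z(z^+,z^-)$ for $|\lambda|=1$, hence for all $\lambda\neq0$. This has two consequences. First,
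\begin{equation}
\label{rotated}
Z(z^+,z^-)\neq0\quad\text{if, for some }\theta,\quad\Re(\e{-\ii\theta}z_x^+)>0\text{ and }\Re(\e{\ii\theta}z_x^-)>0\text{ for all }x.
\end{equation}
Second, choosing $\lambda=|z^+|^{-1/2}$ shows that $Z$ has order at most $\frac12$ in $z^+$. Its restrictions to lines in $z^+$ are thus Hadamard products of genus zero.

Let $v\in\bbR^\bbT$. The function $t\mapsto Z(\frac h2+tv,\frac h2)$ has only real zeros $t_j$: for nonreal $t$, use \eqref{rotated} with $|\theta|<\frac\pi2$ such that $\Re(\e{-\ii\theta}t)=0$. Its second logarithmic derivative at 0 is
\[
\sum_{x,y}v_xv_y(T_{xy}-m_xm_y)=-\sum_jt_j^{-2}\leq0.
\]
This proves (a), and the lower bound in (b) for $x=y$.

Starting from $z^\pm=h/2$, we now either add $\ii s$ to $z_y^+$ with $y\neq x$, or add $-\ii s$ to $z_y^-$ with $y$ arbitrary; here $s>0$. By \eqref{rotated} with $\theta$ close to $\frac\pi2$, $Z$ does not vanish when $z_x^+$ is positive or lies in the upper half-plane. The Hadamard product gives $\Im\,\partial\log Z/\partial z_x^+\leq0$ at $z_x^+=h_x/2$. Dividing by $s\downarrow0$, we obtain
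\[
\langle\vp_x^+;\vp_y^+\rangle\leq0\leq\langle\vp_x^+;\vp_y^-\rangle.
\]
The right side is equal to $\langle\vp_x^+;\vp_y^+\rangle+2G_{xy}$, and (b) follows.
\end{proof}

\section{Local occupancies}
\label{sec markers}

We prove Theorem \ref{thm occ} for $r$ equal to 1 outside a finite set $B$, by induction on $|B|$. The case $B=\emptyset$ is trivial. Throughout this section we assume the claim for sets smaller than $B$, and we translate $B$ so that $0\in B$.

\subsection{Markers}

Fix $\kappa_y\geq\kappa_*$ for $y\in B$. For $A\subset B$ let
\[
V_A=\int_{[0,1]^A}W_r\prod_{y\in A}r_y^{N-1}\e{\kappa_y(r_y^2-1)/2}\,\dd r_y,
\]
where $r=1$ outside $A$. Let
\[
g=\sum_{A\subset B,\,A\not\ni0}\eps^{|A|}V_A,\qquad\tilde g=\sum_{A\subset B,\,A\ni0}\eps^{|A|}V_A,\qquad g_\pm=g\pm\tilde g.
\]
These are continuous local functions of the unit spins. We have $g\geq1$, and $0\leq\tilde g\leq g/2$ by the choice of $\eps$. By the induction hypothesis, $\nu(g|\caT)$ is a constant $\bar g$ that is the same for all translation-invariant Gibbs states. By (G2), every periodic Gibbs state gives $g$ the expectation $\bar g$.

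Let $\nu,\nu'$ be translation-invariant Gibbs states, possibly equal. Let $\xi,\xi'$ be independent samples of the random Gibbs states $\nu(\cdot|\caT)$ and $\nu'(\cdot|\caT)$. We set
\[
p_x=\frac{\xi(\tau_xg_+)}{2\bar g},\qquad v_x=\frac{\xi'(\tau_xg_+)}{2\bar g}-p_x,\qquad p_x(t)=p_x+tv_x\in[\tfrac12,\tfrac34],\quad t\in[0,1].
\]
Our task is to show that $\bbE\,v_0^2=0$.

Fix an integer $\ell\geq4+2\max_{y\in B}\|y\|_\infty$, and let $L$ be a multiple of $2\ell$. We identify $\bbT$ with a box of $\bbZ^d$ and write $\bbL=\bbT\cap(\ell\bbZ)^d$. Let $h\in(0,1]$ and $\delta\in(0,\frac12]$. The random set $X$ contains each point of $\bbL$ independently with probability $\delta$, independently of $\xi,\xi'$. Given $\xi,\xi',X$, the signs $(\eta_x)_{x\in\bbL}$ are independent, and $\eta_x=+1$ with probability $p_x(t)$. The symbol $\bbE$ refers to all this randomness.

We define a random admissible system. Every site has the field $\delta h$. Each $x\in X$ carries in addition a {\bf marker}, which consists of
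\begin{itemize}
\item the measure $\sigma_0+\eta_x\eps w_{\kappa_0}$ and an extra field $h$ at the site $x$;
\item the measures $\sigma_0+\eps w_{\kappa_y}$ at the sites $x+y$, for $y\in B\setminus\{0\}$.
\end{itemize}
All other sites have the measure $\sigma_0$. Let $Z^{\rm per}$ be the partition function without markers and fields. Without fields we would have $Z=Z^{\rm per}\nu_L^{\rm per}(\prod_{x\in X}\tau_xg_{\eta_x})$. By Proposition \ref{prop basic} (c) the first components have a positive law, so that
\begin{equation}
\label{no fields}
\Bigl|\log\frac Z{Z^{\rm per}}-\log\nu_L^{\rm per}\Bigl(\prod_{x\in X}\tau_xg_{\eta_x}\Bigr)\Bigr|\leq h|X|+\delta h|\bbT|.
\end{equation}

The constants $c,C$ below may depend on $d,N,\beta,B,\kappa,\ell$. They do not depend on $h,\delta,L,t$, unless a subscript says so. We write $o(1)$ for a quantity whose absolute value tends to zero when we take $\limsup_{L\to\infty}$ and then $\delta\to0$, for fixed $h$ and uniformly in $t$.

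We need to compare a system with the one obtained by deleting one or two markers, whose correlations we denote with a prime. We claim that, for all $y,z$,
\begin{equation}
\label{delete}
m_y\leq C(m_y'+h),\qquad T_{yz}\geq c\,T_{yz}',\qquad G_{yz}\leq C\,G_{yz}'.
\end{equation}
Indeed, resetting the site measures costs bounded factors by Proposition \ref{prop basic} (d). The extra fields multiply the weight by a function of the first components that lies in $[\e{-2h},\e{2h}]$. They change $Z$ by a bounded factor, and their effect on the three numerators is bounded by parts (a), (b), and (c) of that proposition, respectively.

\subsection{Transverse correlations}

\begin{lemma}
\label{lem IR}
Let $G=(G_{xy})_{x,y\in\bbT}$.
\begin{itemize}
\item[(a)] There is a random variable $\Theta\geq0$ with $\bbE\,\Theta=o(1)$ such that, for all $q\in(0,1]$ and all real symmetric matrices $0\leq M\leq1$ with $\Tr M\leq q|\bbT|$,
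\[
\Tr MG\leq|\bbT|\,\bigl(Cq^{1-2/d}+\Theta\bigr).
\]
\item[(b)] $\delta\,\bbE\Tr G^2=o(1)\,|\bbT|$.
\end{itemize}
\end{lemma}

\begin{proof}
An infinitesimal rotation of all spins in the $(1,2)$-plane, applied to $Z[\vp_x^{(2)}]$, gives $\sum_yh_yG_{xy}=m_x\leq1$. Since $G$ is symmetric with nonnegative entries,
\begin{equation}
\label{Ward}
\|G\|\leq1/(\delta h).
\end{equation}
By Proposition \ref{prop basic} (c) and (d), the field $\psi=(\vp_x^{(2)})_{x\in\bbT}$ has a positive law under $\langle\cdot\rangle$. This law is at most $\e{C(|X|+\delta|\bbT|)}$ times its law under $\nu_L^{\rm per}$.

Let $\Pi$ be the projection onto the Fourier modes $k\in(-\pi,\pi]^d$ with $|k|>\delta^{2/5}$. Let $\Sigma=(-\beta\Delta)^{-1}\Pi$, with $\Delta$ the lattice Laplacian; then $\|\Sigma\|\leq C\delta^{-4/5}$. Gaussian domination \cite{FSS} states that $\nu_L^{\rm per}(\e{(f,\psi)})\leq\e{\frac12(f,(-\beta\Delta)^{-1}f)}$ for even $L$ and real $f$ of sum zero. We apply it to $f=\sqrt{2s}\,\Pi M^{1/2}Y$ with $s=1/(4\|\Sigma\|)$, and we average over a standard Gaussian $Y\in\bbR^\bbT$. We get
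\[
\nu_L^{\rm per}\bigl(\e{s(\Pi\psi,M\Pi\psi)}\bigr)\leq\det\bigl(1-2sM^{1/2}\Sigma M^{1/2}\bigr)^{-1/2}\leq\e{2s\Tr M\Sigma}.
\]
By Jensen's inequality,
\[
\langle(\Pi\psi,M\Pi\psi)\rangle\leq2\Tr M\Sigma+C\delta^{-4/5}(|X|+\delta|\bbT|).
\]
Treating separately the modes with $|k|\leq q^{1/d}$, and using $d\geq3$,
\[
\Tr M\Sigma\leq C\sum_{0<|k|\leq q^{1/d}}|k|^{-2}+Cq^{-2/d}\Tr M\leq Cq^{1-2/d}|\bbT|.
\]
For large $L$ the rank of $1-\Pi$ is at most $C\delta^{2d/5}|\bbT|$. Then \eqref{Ward} gives $\langle\|(1-\Pi)\psi\|^2\rangle\leq C\delta^{1/5}|\bbT|/h$. This proves (a) with $\Theta=C(\delta^{1/5}/h+\delta^{-4/5}|X|/|\bbT|)$.

For (b), let $M$ be the spectral projection of $G$ onto the eigenvalues larger than $\delta^{-1/2}$. Since $G\geq0$ and $\Tr G\leq|\bbT|$, we can take $q=\delta^{1/2}$. Then $\delta\Tr G^2\leq\delta^{1/2}|\bbT|+h^{-1}\Tr MG$, and (a) applies.
\end{proof}

\subsection{The relative entropy of the signs}

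Let $H(p)=-p\log p-(1-p)\log(1-p)$, and
\[
\Psi(t)=\frac1{\delta|\bbL|}\,\bbE\Bigl[\log\frac Z{Z^{\rm per}}+\sum_{x\in X}\bigl(H(p_x(t))-\log2\bar g\bigr)\Bigr].
\]

\begin{lemma}
\label{lem ends}
We have $\Psi(t)\leq Ch+o(1)$ for all $t\in[0,1]$, and $\Psi(t)\geq-Ch-o(1)$ for $t=0,1$.
\end{lemma}

\begin{proof}
By \eqref{no fields}, we can replace $Z/Z^{\rm per}$ by $\nu_L^{\rm per}(\prod_{x\in X}\tau_xg_{\eta_x})$ at the cost of $Ch$.

For the upper bound we use Jensen's inequality twice, for the signs and then for $X$. Since $g_++g_-=2g$,
\[
\delta|\bbL|\,(\Psi(t)-Ch)\leq\bbE\log\nu_L^{\rm per}\Bigl(\prod_{x\in X}\frac{\tau_xg}{\bar g}\Bigr)\leq\log\nu_L^{\rm per}(\e{\delta U}),\qquad U=\sum_{x\in\bbL}\Bigl(\frac{\tau_xg}{\bar g}-1\Bigr).
\]
By convexity in $\delta$, the last logarithm is at most $\delta|\bbL|\,\nu_{L,\delta}(g/\bar g-1)$, where $\nu_{L,\delta}$ is the probability measure proportional to $\e{\delta U}\nu_L^{\rm per}$. Any limit point of $\nu_{L,\delta}$ as $L\to\infty$ and $\delta\to0$ is a periodic Gibbs state. Hence $\nu_{L,\delta}(g/\bar g-1)=o(1)$.

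We turn to $t=0$; the case $t=1$ is the same with $\xi'$. The measure $\nu_L^{\rm per}$ is at least $\e{-CL^{d-1}}$ times the restriction of $\xi$ to the box. Let $\Lambda=\{-n,\dots,n\}^d$ with $n\geq\ell$. Call $x\in X$ isolated if it is at sup-distance more than $3n$ from the rest of $X$ and from the boundary of the box. The expected number of other points of $X$ is at most $Cn^d\delta^2|\bbL|+CnL^{d-1}$. For these we use $g_\pm\geq\frac12$. For the isolated points, the Markov property and Jensen's inequality give
\[
\log\xi\Bigl(\prod_x\tau_xg_{\eta_x}\Bigr)=\log\xi\Bigl(\prod_x\tau_x\gamma_\Lambda g_{\eta_x}\Bigr)\geq\sum_x\xi\bigl(\log\tau_x\gamma_\Lambda g_{\eta_x}\bigr).
\]
We replace $\tau_x\gamma_\Lambda g_\pm$ by the numbers $\xi(\tau_xg_\pm)$, which are $2\bar gp_x$ and $2\bar g(1-p_x)$. The expected error per point is at most $C\sum_\pm\nu(|\gamma_\Lambda g_\pm-\nu(g_\pm|\caT)|)$, and this tends to 0 as $n\to\infty$ by (G1). After the replacement, the average over $\eta_x$ is $\log2\bar g-H(p_x)$. This cancels the other term in $\Psi(0)$.
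\end{proof}

We write $\Av[Y_x]=|\bbL|^{-1}\sum_{x\in\bbL}\bbE\,Y_x$.

\begin{lemma}
\label{lem concave}
For all $t\in[0,1]$,
\[
-\Psi''(t)\geq c\,\Av\Bigl[v_x^2\Bigl(\frac h{h+\sqrt{m_x}}+T_{xx}\Bigr)\Bigr]-o(1).
\]
\end{lemma}

\begin{proof}
Let
\[
\zeta_x=v_x\,\frac{1_{\eta_x=+1}-p_x(t)}{p_x(t)(1-p_x(t))}.
\]
Given $\xi,\xi',X$, these variables are independent and centred, and $|v_x|\leq|\zeta_x|\leq1$. Differentiating the law of the signs and the entropy, we find
\[
\delta|\bbL|\,\Psi''(t)=\bbE\sum_{x\neq y\in X}\zeta_x\zeta_y\log Z-\bbE\sum_{x\in X}\zeta_x^2.
\]

For $x,y\in X$, define $S_x$ and $R_{xy}$ by \eqref{def S} and \eqref{def R}, and let $K_{xy}=1-R_{xy}$. Proposition \ref{prop basic} gives $h\leq\langle S_x\rangle\leq C$ and $h^2\leq\langle S_xS_y\rangle\leq C$. Hence $|\log R_{xy}+K_{xy}|\leq C_hK_{xy}^2$.

Let $x\neq y$. By Proposition \ref{prop erase}, each of $Z[S_x]$, $Z[S_y]$, $Z[S_xS_y]$ is independent of $\eta_x$ or of $\eta_y$. We can therefore replace $\log Z$ by $\log R_{xy}$ in the sum above. Further, $K_{xy}=-\langle S_x;S_y\rangle/(\langle S_x\rangle\langle S_y\rangle)$ is a positive semidefinite matrix by Proposition \ref{prop ineq} (a). Thus $-\sum_{x\neq y}\zeta_x\zeta_yK_{xy}\leq\sum_x\zeta_x^2(1-R_{xx})$, and
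\begin{equation}
\label{key}
\delta|\bbL|\,\Psi''(t)\leq-\bbE\sum_{x\in X}v_x^2R_{xx}+C_h\,\bbE\sum_{x\neq y\in X}K_{xy}^2.
\end{equation}

Consider the last term. By Proposition \ref{prop ineq} (b) and \eqref{delete}, we have $|K_{xy}|\leq C_h\sum G'_{x'y'}$. The sum is over $x',y'$ at distance at most 1 from $x,y$, and the prime on $G$ means that both markers are deleted. The system without them has the law of our random system conditioned on $x,y\notin X$, an event of probability at least $\frac14$. Therefore, by Lemma \ref{lem IR} (b),
\[
\bbE\sum_{x\neq y\in X}K_{xy}^2\leq C_h\,\delta^2\,\bbE\Tr G^2=o(1)\,\delta|\bbL|.
\]

In the first term of \eqref{key}, let the prime refer to deleting the marker at $x$. Positivity gives $\langle S_x^2\rangle\geq h\langle S_x\rangle$ and $\langle S_x^2\rangle\geq cT_{xx}\geq cT_{xx}'$. Eq.\ \eqref{delete} and Proposition \ref{prop basic} (e) give $\langle S_x\rangle\leq C(h+\sqrt{m_x'})$. Consequently
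\[
R_{xx}\geq c\Bigl(\frac h{h+\sqrt{m_x'}}+T_{xx}'\Bigr).
\]
The right side is bounded and does not depend on whether $x\in X$. It is equal to the same expression without primes when $x\notin X$. So we can replace $1_{x\in X}$ by $\delta$ and then drop the primes, with an error $O(\delta)$ in $\Psi''(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm occ}]
There is $t\in(0,1)$, depending on $h,\delta,L$, such that $\frac14\Psi''(t)=\Psi(0)+\Psi(1)-2\Psi(\frac12)$. For this $t$, Lemmas \ref{lem ends} and \ref{lem concave} give
\begin{equation}
\label{two bounds}
\Av\Bigl[\frac{v_x^2}{h+\sqrt{m_x}}\Bigr]\leq C+o(1),\qquad\Av[v_x^2T_{xx}]\leq Ch+o(1).
\end{equation}
Assume that $a=\bbE\,v_0^2>0$. By translation invariance, $\Av[v_x^2]=a$. The Cauchy--Schwarz inequality and the first bound give
\[
a^2\leq(C+o(1))\bigl(h+\Av[v_x^2m_x]^{1/2}\bigr).
\]
Hence there is $b>0$, independent of $h$, such that $\Av[v_x^2m_x]\geq b-o(1)$ for all small $h$.

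Let $D=\{\ell,2\ell,\dots,n\ell\}^d$. By Jensen's inequality and Proposition \ref{prop ineq} (b),
\begin{align*}
b^2-o(1)&\leq\frac1{|\bbL|\,|D|^2}\,\bbE\sum_{z\in\bbL}\;\sum_{x,y\in z+D}v_x^2v_y^2\,m_xm_y\\
&\leq\frac1{|\bbL|\,|D|^2}\,\bbE\sum_{z\in\bbL}\;\sum_{x,y\in z+D}\bigl(v_x^2T_{xy}+2G_{xy}\bigr).
\end{align*}
For the terms with $G$, we extend the sum to $z\in\bbT$. We apply Lemma \ref{lem IR} (a) with $M=A^{\rm T}A$, where $A$ averages over translates of $D$, and $q=n^{-d}$. These terms contribute at most $Cn^{2-d}+o(1)$.

For the other terms, iterating Proposition \ref{prop basic} (e) along a path gives $T_{xy}\leq C_nT_{xx}^\lambda$ with $\lambda=2^{-d\ell n}$. By Jensen's inequality and the second bound in \eqref{two bounds}, they contribute at most $C_n(Ch+o(1))^\lambda$. Letting $L\to\infty$ and $\delta\to0$, we get
\[
b^2\leq Cn^{2-d}+C_nh^\lambda.
\]
This fails if we choose $n$ large and then $h$ small. Hence $v_0=0$ almost surely.

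All terms of $g_+$ other than $\eps^{|B|}V_B$ are covered by the induction hypothesis. Thus the independent random variables $\xi(V_B)$ and $\xi'(V_B)$ are almost surely equal. They are then constant, and the constant does not depend on the state. It follows that $\nu(V_B|A)$ is the same for all translation-invariant Gibbs states $\nu$ and all $A\in\caT$ with $\nu(A)>0$. This holds for all $\kappa_y\geq\kappa_*$. The functions $\prod_y\e{j_yr_y^2/2}$, $j\in\bbN_0^B$, span a dense subalgebra of $C([0,1]^B)$. So these numbers determine the continuous function $r\mapsto\nu(W_r|A)$, which is therefore independent of $\nu$ and $A$. This completes the induction.
\end{proof}

\section{From local occupancies to spin correlations}
\label{sec final}

Fix a component $i$ and write $\vp_x^{(i)}=\rho_xs_x$ with $\rho_x=|\vp_x^{(i)}|$. Let $\caF_i$ be the $\sigma$-algebra generated by $\rho$ and the other components. In a Gibbs state, all $\rho_x$ belong to $(0,1)$ almost surely. The conditional law of the signs given $\caF_i$ is almost surely a Gibbs state of the Ising model with couplings $J_{xy}=\beta\rho_x\rho_y$. We denote the plus state of this model by $\langle\cdot\rangle^+$, and we write $s_A=\prod_{x\in A}s_x$. Standard properties of Ising ferromagnets can be found in \cite[Chapter 3]{FV}.

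\subsection{The signs of one component}

\begin{lemma}
\label{lem signs}
Let $\nu$ be a translation-invariant Gibbs state.
\begin{itemize}
\item[(a)] Almost surely, $\nu(s_A|\caF_i)=\langle s_A\rangle^+$ for all finite $A$ of even cardinality.
\item[(b)] If $\nu$ is ergodic and $\nu(\vp_0^{(i)})=0$, then the Ising model has almost surely a unique Gibbs state.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Xi_t$ be the gradient flow of $(\vp^{(i)})^2$ on the sphere, acting on every spin, and let $\e{j_t}$ be its one-site Jacobian. It commutes with sign flips and preserves signs. With a dot for the derivative at $t=0$, we have $\dot\rho=2\rho(1-\rho^2)$. Thus $\dot J_e>0$ almost surely.

For a box $\Lambda$, let $\hat E=\beta\sum_{\{x,y\}\subset\Lambda}\sum_{j\neq i}\vp_x^{(j)}\vp_y^{(j)}$, and
\[
E=\hat E+\sum_{e\subset\Lambda}J_es_e,\qquad E^+=\hat E+\log Z_\Lambda^+(J).
\]
Here $Z_\Lambda^+$ is the Ising partition function with plus signs on the inner boundary of $\Lambda$. Let $E^\#$ be either function. By a change of variables, the exponential of
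\[
D_t=E^\#\circ\Xi_t-E^\#+\sum_{x\in\Lambda}j_t(\vp_x)
\]
has mean 1 under the probability measure proportional to $\e{E^\#}\prod_{x\in\Lambda}\sigma_0(\dd\vp_x)$. The restriction of $\nu$ to $\Lambda$ is at most $\e{C|\partial\Lambda|}$ times this measure; for $E^+$ this holds on functions that do not depend on the signs, such as $D_t$. Jensen's inequality gives $\nu(D_t)\leq C|\partial\Lambda|$.

By convexity, the increment of $\log Z_\Lambda^+$ is at least $\sum_e(J_e\circ\Xi_t-J_e)\langle s_e\rangle_\Lambda^+$. We divide by $|\Lambda|$, let $\Lambda\uparrow\bbZ^d$, and then let $t\to0$ from both sides. We obtain
\[
b+\sum_e\nu(\dot J_es_e)=0,\qquad b+\sum_e\nu\bigl(\dot J_e\langle s_e\rangle^+\bigr)=0.
\]
The sums are over the $d$ edges from the origin in the positive directions. The constant $b$ comes from $\hat E$ and $j_t$, and it is the same in both equations. Since $\nu(s_e|\caF_i)\leq\langle s_e\rangle^+$ and $\dot J_e>0$, the claim (a) holds when $A$ is an edge.

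Lebowitz's inequality \cite{Leb} states that any Gibbs state $\langle\cdot\rangle'$ of an Ising ferromagnet satisfies
\[
\langle s_A\rangle^+-\langle s_A\rangle'\geq\bigl|\langle s_{A'}\rangle^+\langle s_As_{A'}\rangle'-\langle s_{A'}\rangle'\langle s_As_{A'}\rangle^+\bigr|
\]
for all finite $A,A'$. We have $\langle s_e\rangle^+>0$, so equality in (a) passes from $A$ to $A\triangle e$. Every even set is reached in this way.

For (b), we use (a) and Griffiths' inequality $\langle s_xs_y\rangle^+\geq\langle s_x\rangle^+\langle s_y\rangle^+$ to get
\[
\nu\Bigl(\Bigl[\frac1{|\Lambda|}\sum_{x\in\Lambda}\vp_x^{(i)}\Bigr]^2\Bigr)\geq\nu\bigl(\rho_0\langle s_0\rangle^+\bigr)^2.
\]
The left side tends to zero by ergodicity. So $\langle s_x\rangle^+=0$ for all $x$, which implies uniqueness.
\end{proof}

\subsection{Following a transverse wire}

Let $k\in\bbN_0^{\bbZ^d}$ have finite support, and let $\nu$ be a Gibbs state. We define a finite measure $\nu_k$ by replacing $\sigma_0$ with $\sigma_{k_x}$ at each site, without normalising:
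\begin{equation}
\label{def nuk}
\nu_k[F]=\int\nu\bigl(F(r\vp)\,W_r(\vp)\bigr)\prod_{x:\,k_x\geq1}\frac{r_x^{N-1}}{(k_x-1)!}\Bigl(\frac{1-r_x^2}2\Bigr)^{k_x-1}\dd r_x.
\end{equation}
For a finite nearest-neighbour walk $\omega=(\omega_0,\dots,\omega_n)$, let $|\omega|=n$, and let $k(\omega)_x$ be its number of visits to $x$. The next lemma is the expansion of \cite{BFS} in infinite volume. The point is that no term comes from infinity.

\begin{lemma}
\label{lem walks}
Let $\nu$ be a Gibbs state such that the Ising model of the component $i$ has almost surely a unique Gibbs state. Then, for all $k$, all $x$, and all polynomials $F$,
\[
\nu_k[\vp_x^{(i)}F]=\sum_z\sum_{\omega:x\to z}\beta^{|\omega|}\,\nu_{k+k(\omega)}\Bigl[\frac{\partial F}{\partial\vp_z^{(i)}}\Bigr].
\]
\end{lemma}

\begin{proof}
We first fix $\rho\in(0,1]^{\bbZ^d}$ with a unique Ising state, and we consider the variables $t_x=\rho_xs_x$. Let $\pi_0^\rho=\frac12(\delta_\rho+\delta_{-\rho})$, and for $j\geq1$ let
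\[
\pi_j^\rho(\dd t)=\frac\rho{2(j-1)!}\Bigl(\frac{\rho^2-t^2}2\Bigr)^{j-1}1_{|t|\leq\rho}\,\dd t.
\]
Then $\pi_j^\rho[tf]=\pi_{j+1}^\rho[f']$ and $\pi_j^\rho[1]=\rho^{2j}/(2j-1)!!\leq1/j!$. Let $[F]_{\Lambda,j}$ be the Ising integral of $F$ in $\Lambda$, with site measures $\pi_{j_x}^{\rho_x}$ and with $t_y=\rho_y$ outside, divided by the partition function for $j=0$. For large $\Lambda$, this is the plus expectation of a local function that does not depend on $\Lambda$. So it converges to a limit $[F]_j$.

We have $[t_xF]_{\Lambda,j}=[\partial_xF+\beta\sum_{y\sim x}t_yF]_{\Lambda,j+1_x}$ for $x\in\Lambda$. We iterate this identity until the walk leaves $\Lambda$. The remainder after $n$ steps is at most $C(2d\beta|\Lambda|)^n/n!$. Hence
\begin{equation}
\label{BFS}
[t_xF]_{\Lambda,0}=\sum_z\sum_{\substack{\omega:x\to z\\\omega\subset\Lambda}}\beta^{|\omega|}[\partial_zF]_{\Lambda,k(\omega)}+\sum_{\substack{z\in\Lambda,\,y\notin\Lambda\\y\sim z}}\;\sum_{\substack{\omega:x\to z\\\omega\subset\Lambda}}\beta^{|\omega|+1}\rho_y\,[F]_{\Lambda,k(\omega)}.
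\end{equation}
The case $F=1$ shows that the second term is bounded by $\|F\|_\infty[t_x]_{\Lambda,0}$. This tends to 0 as $\Lambda\uparrow\bbZ^d$, by uniqueness.

For the first term, $[1]_{\Lambda,j}$ is an integral of ratios $Z_\Lambda^+(J')/Z_\Lambda^+(J)$ with $0\leq J'\leq J$. These ratios increase with $\Lambda$, because $\langle s_e\rangle_\Lambda^+$ decreases. The case $F=t_z$ of \eqref{BFS} and monotone convergence then give $\sum_{\omega:x\to z}\beta^{|\omega|}[1]_{k(\omega)}\leq1$. Since $|[\partial_zF]_{\Lambda,j}|\leq\|\partial_zF\|_\infty[1]_j$, dominated convergence yields
\begin{equation}
\label{BFS infinite}
[t_xF]_0=\sum_z\sum_{\omega:x\to z}\beta^{|\omega|}[\partial_zF]_{k(\omega)},
\end{equation}
and the sum of the absolute values is bounded uniformly in $\rho$.

Under $\nu_k$, the signs given $\caF_i$ again form an Ising Gibbs state with couplings $\beta\rho_x\rho_y$. By \eqref{def nuk}, these differ on finitely many edges from couplings sampled with $\nu$, so uniqueness still holds. We now integrate \eqref{BFS infinite} with respect to $\nu_k$. Sampling a spin from $\sigma_k$, and then redrawing its $i$th component from $\pi_j^{|\vp^{(i)}|}$, gives the measure $\sigma_{k+j}$. Indeed, the two measures agree for $j=0$, and both satisfy the first identity of \eqref{div}, which determines all moments at the next value of $j$. Thus the integral of $[F]_j$ is $\nu_{k+j}[F]$, and the lemma follows.
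\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Gibbs}]
Call an ergodic Gibbs state {\it aligned} if its magnetisation $\nu(\vp_0)$ is a nonnegative multiple of $e_1$. Every ergodic Gibbs state can be rotated into an aligned one.

Consider the Gibbs states $\nu(\cdot|A)$, with $\nu$ aligned and $A\in\caT$ of positive probability. By Lemma \ref{lem signs} (b), they satisfy the hypothesis of Lemma \ref{lem walks} for every $i\geq2$. By Theorem \ref{thm occ} and \eqref{def nuk}, the numbers $\nu(\cdot|A)_k[1]$ are the same for all of them. Lemma \ref{lem walks} lowers the degree of a polynomial. By induction on the degree, simultaneously for all $k$, we conclude that
\begin{equation}
\label{transverse}
\text{the law of }(\vp^{(2)},\dots,\vp^{(N)})\text{ under }\nu(\cdot|A)\text{ depends neither on }\nu\text{ nor on }A.
\end{equation}
These components generate $\caF_1$, because spins have unit length.

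Let $\nu,\nu'$ be aligned, and let $I$ be the reflection of the first component. By \eqref{transverse} and Lemma \ref{lem signs} (a) with $i=1$, we have $\nu+I\nu=\nu'+I\nu'$. By (G3), $\nu'$ is either $\nu$ or $I\nu$. If $\nu(\vp_0)\neq0$, then $I\nu$ is not aligned. If $\nu(\vp_0)=0$, then $I\nu=\nu$ by Lemma \ref{lem signs} (b). In both cases $\nu'=\nu$.

So there is exactly one aligned state $\nu$; we write $\nu(\vp_0)=m_*e_1$. It is invariant under the orthogonal maps that fix $e_1$, and under all of $O(N)$ if $m_*=0$. We can thus define $\nu^a$ as the image of $\nu$ under any $O$ with $Oe_1=a$. The states $\nu^a$ are all the ergodic Gibbs states.

It remains to check extremality in (a). We claim that the conditional law of the signs given $\caF_1$ is $\langle\cdot\rangle^+$. If $m_*=0$ this is Lemma \ref{lem signs} (b). If $m_*>0$, Lemma \ref{lem signs} (a) says that its symmetrisation is the average of the plus and minus states. These are extremal, so the conditional law is a mixture of the two. Under $\nu$ the spatial average of $\vp^{(1)}$ is almost surely $m_*>0$. Under the minus state its expectation is nonpositive. So the minus state has weight zero, which proves the claim. The plus state is trivial on the tail, hence $\nu(A|\caF_1)\in\{0,1\}$ for $A\in\caT$. But \eqref{transverse} says that $\nu(A|\caF_1)=\nu(A)$. Thus $\nu$ is extremal.

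The claim (b) for translation-invariant states now follows from (G3). By (G2), a periodic Gibbs state has a $\caT$-measurable density $f$ with respect to some $\int\nu^a\pi(\dd a)$. Since $f$ is $\nu^a$-almost surely constant, the state is $\int\nu^a\,\nu^a(f)\,\pi(\dd a)$.

Finally, every limit point of $\nu_L^{\rm per}$ is a Gibbs state that is invariant under translations and rotations. Averaging its representation (b) over $O(N)$ shows that it is $\int\nu^a\sigma_0(\dd a)$. The states $\nu^a$ are clustering, so $\nu^a(\vp_0\cdot\vp_x)\to m_*^2$ as $\|x\|\to\infty$. This proves (c).
\end{proof}

\renewcommand{\refname}{\small References}
\end{document}
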